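\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Polynomial mixing of the 2D Kawasaki dynamics in the phase coexistence region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Kawasaki (spin-exchange) dynamics for the low-temperature Ising model in a square of side $L$ with plus boundary conditions, at a magnetization inside the coexistence interval. At equilibrium the excess minus spins condense into a single Wulff droplet. The slowest mode is believed to be the diffusion of this droplet, which would give a relaxation time of order $L^3$. The best upper bound has remained the $e^{O(L)}$ of Cancrini, Cesi and Martinelli (1999), who also showed that this is the true order under free boundary conditions.

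In this paper we prove that the worst-case mixing time is polynomial in $L$, at all sufficiently low temperatures and at every magnetization for which the Wulff droplet fits inside the box. The dynamics is not monotone, so the tools developed for the Glauber dynamics are unavailable. We show instead that any bottleneck would have to be in local equilibrium on scale $\log L$. Cut-and-paste operations on long contours, which are exact up to polynomial factors, then force it to contain a Wulff droplet and allow any two such droplets to be exchanged.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction, main result, and key ideas}

A binary mixture that is cooled below its critical temperature separates into two phases. Since the amount of each species is conserved, the minority phase cannot simply disappear. It forms many droplets, the larger of which grow at the expense of the smaller, until a single droplet of the optimal shape remains. The classical theory of Lifshitz and Slyozov~\cite{LS} predicts that in a container of side $L$ this takes a time of order $L^3$. The standard microscopic model of the process is the spin-exchange dynamics of Kawasaki~\cite{Ka} for the Ising model. In this article we address the basic question of whether, in two dimensions and at a fixed low temperature, it reaches equilibrium in polynomial time.

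We first fix the setting. Let $\Lambda=\{1,\dots,L\}^2$, and extend every configuration $\sigma\in\{\pm1\}^\Lambda$ by $+1$ outside $\Lambda$. Let $E(\sigma)$ be the set of dual edges that separate opposite spins, and let $N(\sigma)$ be the number of minus spins. The \emph{canonical Ising measure} with plus boundary conditions is
\[
\nu(\sigma)=\frac1Z\,w(\sigma)\,\mathbf 1\{N(\sigma)=n\}\,,\qquad w(\sigma)=e^{-2\beta|E(\sigma)|}\,.
\]
In the \emph{Kawasaki dynamics}, each pair of neighboring sites of $\Lambda$ exchanges its spins at rate $1\wedge w(\sigma')/w(\sigma)$, where $\sigma'$ is the resulting configuration. This chain is reversible for $\nu$. Its mixing time $\tmix$ is the first time at which its law is within $1/4$ of $\nu$ in total variation, from every initial state.

Let $m^*$ be the spontaneous magnetization, and let $\alpha=(1-m^*)/2$ be the density of minus spins in the plus phase. We parametrize $n$ by the volume fraction $a$ of the minus phase:
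\[
n=(\alpha+m^*a)L^2\,.
\]
The magnetization is then $m^*(1-2a)$, and the coexistence region is $0<a<1$. Let $\tau$ be the surface tension, extended to a norm on $\R^2$, and let $W=\{x:x\cdot v\le\tau(v)\text{ for all }v\}$ be the Wulff shape. Write $\tau_0=\tau((1,0))$. A dilate of $W$ of area $aL^2$ fits strictly inside the box if and only if
\[
a<a_\beta:=\frac{|W|}{4\tau_0^2}\,.
\]
The Wulff shape tends to a square as $\beta\to\infty$, so $a_\beta\to1$. In this range the equilibrium picture of a single Wulff droplet is given by the Dobrushin--Koteck\'y--Shlosman theorem~\cite{DKS,IS}.

Much less is known about the dynamics. At high temperatures the relaxation time has order $L^2$~\cite{LY,CM}. At low temperatures, Cancrini, Cesi and Martinelli~\cite{CCM} proved an upper bound of $e^{O(L)}$ for all boundary conditions. They also proved an exponential lower bound for free boundary conditions, under which a small droplet is stuck in a corner. Plus boundary conditions repel the droplet, and the relaxation time is then predicted to be of order $L^3$~\cite{FMM}. To our knowledge, however, the bound $e^{O(L)}$ has not been improved; see~\cite{COR} for a recent statement of the problem of polynomial mixing. The motion of the droplet has been described in the limit $\beta\to\infty$~\cite{GL}, and there has been progress on random and general bounded-degree graphs~\cite{BBD,KPPY}.

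For the non-conservative Glauber dynamics with plus boundary conditions, the successive bounds of~\cite{Ma,MT,LMST} culminated in the recent proof of polynomial mixing by Ganguly and Gheissari~\cite{GG26}. That line of work relies on two features which are lost under a conservation law.
\begin{enumerate}
\item The Glauber dynamics is monotone. It suffices to study two extremal initial states, and censoring reduces the problem to a single interface. For the Kawasaki dynamics every initial state has to be treated, including those with many droplets or with labyrinthine interfaces.
\item Without the constraint, the equilibrium is a pure phase with decaying correlations. The measure $\nu$ lives on a large deviation event. Its droplet is held in balance by an effective field of order $1/L$, which is itself determined by the entire configuration.
\end{enumerate}

\subsection{Statement of the main result}

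\begin{theorem}\label{thm:main}
There exists $\beta_0$ with the following property. For every $\beta\ge\beta_0$ and every compact interval $\mathcal I\subset(0,a_\beta)$, there exists $K=K(\beta,\mathcal I)$ such that for all $L\ge2$ and all $n$ with $a\in\mathcal I$, the Kawasaki dynamics on $\Lambda$ with plus boundary conditions satisfies
\[
\tmix\le L^{K}\,.
\]
\end{theorem}

In particular the spectral gap is at least an inverse polynomial, and every initial configuration coarsens to a single Wulff droplet in polynomial time. Together with~\cite{CCM}, this shows that the boundary condition decides between polynomial and exponential mixing.

We do not obtain the predicted exponent $3$. We also do not treat temperatures close to the critical one, or the range $a\ge a_\beta$ in which the droplet is pressed against the walls. Uniformity as $a\downarrow0$ should not be expected, since there the droplet competes with a supersaturated vapor~\cite{BCK}.

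\subsection{Main ideas in the proof}
If the theorem fails, then there is a set $S$ of configurations such that both $S$ and its complement have a superpolynomially small boundary. We call such sets \emph{traps}. A trap may have exponentially small probability, so equilibrium estimates say nothing about it directly. On the other hand, any transformation that can be carried out with polynomial congestion must keep almost all of its mass inside it. We use more and more such transformations, until $S$ and $S^c$ can no longer be kept apart.

\medskip\noindent\textbf{Traps are locally in equilibrium.}
All the cells of a grid of mesh $O(\log L)$ can be resampled simultaneously at polynomial cost. The resampled law is a product measure in a field of order $1/\log L$, conditioned on an event of polynomial probability. Hence a trap obeys all local zero-field estimates that hold uniformly over boundary conditions. It follows that its long contours are nearly straight on scale $\log L$ and stay a large multiple of $\log L$ apart, so that they hardly interact.

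\medskip\noindent\textbf{Surgeries and the Wulff equation.}
A long piece of such a contour can be translated by sending a kink along it. Pieces can also be deleted or inserted, at a cost given by the surface tension. As long as the number of cuts is bounded and the area is preserved up to $O(L)$, all errors are polynomial. A trap cannot afford any surgery of negative cost. By convex duality this yields an approximate Euler--Lagrange equation, and we deduce that all long contours are close to Wulff shapes of a common radius.

\medskip\noindent\textbf{Leaving the walls, and collisions.}
The weight of an individual contour increases near a wall, so a droplet cannot be pulled off the wall by a rigid translation. We instead move the wall, one site at a time, using a coupling that remains local in the presence of the droplet. Once detached, a droplet can be translated until it nearly hits another one, which local equilibrium forbids. So there is only one droplet. A further surgery shows that it is within $O(\sqrt{L\log L})$ of a Wulff shape.

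\medskip\noindent\textbf{Exchanging two droplets.}
Finally, we take one such droplet from $S$ and one from $S^c$, and gradually exchange their boundaries along three arcs. The three endpoints give enough freedom to keep the curves closed and to control the area of the first. The error in the area of the second is quadratic in the distance between the droplets, hence $O(L\log L)$, and this costs only a polynomial factor.

\medskip
Some ingredients are adapted from earlier work. Encoding a path by a complementary configuration goes back to Jerrum and Sinclair~\cite{JS}, and bounds that are exponential in the cut-width were proved for the Kawasaki dynamics in~\cite{CCM}. The two-replica clusters of Section~\ref{sec:swap} are those of~\cite{RMC}. Lemma~\ref{lem:local} is a version of estimates of Coquille and Velenik~\cite{CV}. Interface and bulk are also separated on scale $\log L$ in~\cite{GG26}, and monotone couplings to enlarged domains were used to control Ising interfaces in~\cite{MT,LMST,GG21}.

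\subsection{Organization of the article}
Section~\ref{sec:prelim} contains notation and equilibrium estimates. In Section~\ref{sec:traps} we prove the a priori regularity of traps and reduce the problem to one about long contours. Section~\ref{sec:surgery} develops the surgeries. These are used in Sections~\ref{sec:shape} and~\ref{sec:one} to identify the contours in a trap, and in Section~\ref{sec:exchange} to prove Theorem~\ref{thm:main}. The construction that detaches a droplet from the walls is deferred to Section~\ref{sec:wall}.

\section{Contours, random lines, and other preliminaries}\label{sec:prelim}

\subsection{Arcs and their weights}
The \emph{box} is the square $[\frac12,L+\frac12]^2$, and its sides are the \emph{walls}. Given a set $E$ of dual edges, we link its edges at each vertex as follows. At a vertex of degree two, the two edges are linked. At any other vertex, south is linked to east, and north to west, whenever both edges are present. This decomposes $E(\sigma)$ into closed \emph{contours}.

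An \emph{arc} of $E$ is an oriented sequence of distinct, consecutively linked edges. Its \emph{displacement} is the vector from its first vertex to its last. For an arc $\lambda$, let $[\lambda]$ consist of its edges, together with all edges at those interior vertices where $\lambda$ uses neither the south-east nor the north-west pair. Then $\lambda$ is an arc of $E$ if and only if $E\cap[\lambda]=\lambda$.

For a finite set $G$ of dual edges and a set $P$ of vertices, let $Z_G(P)$ be the sum of $e^{-2\beta|E|}$ over the sets $E\subset G$ whose odd-degree vertices (\emph{sources}) form $P$. Then $\langle P\rangle_G=Z_G(P)/Z_G(\emptyset)$ is a correlation function of the dual Ising model. By Griffiths' inequalities it is increasing in $G$, and $\langle P\triangle P'\rangle_G\ge\langle P\rangle_G\langle P'\rangle_G$. The \emph{random-line weight}~\cite{PV} of an arc $\lambda\subset G$ is
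\[
q_G(\lambda)=e^{-2\beta|\lambda|}\,Z_{G\setminus[\lambda]}(\emptyset)/Z_G(\emptyset)\,.
\]
We write $q$ for the full-plane limit and $q_\Lambda$ for the weight in the box. For a contour $\gamma$, the weight $q_\Lambda(\gamma)$ is the probability that $\gamma$ is present under the unconstrained zero-field measure. An edge set with sources $\{x,y\}$ has at least one arc from $x$ to $y$, and at most a bounded number, so
\begin{equation}\label{eq:rl}
\langle x,y\rangle_G\le\sum_{\lambda:x\to y}q_G(\lambda)\le C\langle x,y\rangle_G\,.
\end{equation}

We use two facts from~\cite{CIV}. First, in the full plane,
\begin{equation}\label{eq:oz}
c|v|^{-1/2}e^{-\tau(v)}\le\langle x,x+v\rangle\le e^{-\tau(v)}\qquad(v\ne0)\,.
\end{equation}
Second, $\partial W$ is smooth and has positive curvature. Let $\xi(v)$ be the point of $\partial W$ at which the counterclockwise tangent has the direction of $v$, and abbreviate $\xi(\theta)=\xi((\cos\theta,\sin\theta))$. Thus $\xi'(\theta)$ is a positive multiple of $(\cos\theta,\sin\theta)$. Write $x\times v=x_1v_2-x_2v_1$. Since $W$ is invariant under quarter turns,
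\begin{equation}\label{eq:convex}
\tau(v)-\xi(V)\times v\asymp|v|\,\Big|\frac v{|v|}-\frac V{|V|}\Big|^2\,.
\end{equation}
In particular the left-hand side is nonnegative.

\begin{lemma}\label{lem:bk}
Let $E\subset G$ have law proportional to $e^{-2\beta|E|}$, with any prescribed set of sources. The probability that $E$ has edge-disjoint arcs from $x_i$ to $y_i$, for $1\le i\le k$, is at most
\[
\frac{C^k}{\langle P'\rangle_G}\prod_ie^{-\tau(y_i-x_i)}\,,\qquad P'=\{x_1\}\triangle\{y_1\}\triangle\cdots\triangle\{y_k\}\,.
\]
\end{lemma}

\begin{proof}
Let $P$ be the set of sources. Given arcs $\lambda_1,\dots,\lambda_k$, put $G_i=G\setminus\bigcup_{j\le i}[\lambda_j]$. These arcs are present with probability $\prod_iq_{G_{i-1}}(\lambda_i)\cdot\langle P\triangle P'\rangle_{G_k}/\langle P\rangle_G$. The last ratio is at most $1/\langle P'\rangle_G$ by Griffiths' inequalities. Now sum over $\lambda_k,\dots,\lambda_1$, in this order, using \eqref{eq:rl} and \eqref{eq:oz}.
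\end{proof}

\subsection{Scales and notational conventions}
Throughout, $\beta$ is large and fixed, $a\in\mathcal I$, and $L\to\infty$. We choose a small $\delta$, then a much smaller $\e$, and then four scales
\[
r=K_1\log L\,,\qquad\ell=K_2\log L\,,\qquad R=K_3\log L\,,\qquad\bar R=K_4\log L\,.
\]
Each $K_i$ is large in terms of all the earlier choices; in particular $\ell^2/R\le r$. We also set $\ell_*=\sqrt{\ell R}$, so that $\ell\ll\ell_*\ll R$.

\emph{The constants $c,C$, and those implicit in $O(\cdot)$, depend only on $\beta$ and $\mathcal I$.} They may change from line to line. In contrast, $\poly$ denotes a power of $L$ whose exponent may also depend on $\delta,\e$ and the $K_i$, and $\negl$ denotes a quantity smaller than every power of $L$. We omit integer parts.

\subsection{Straight arcs}
An arc is \emph{straight}, with direction $\mathbf t$, if each of its sub-arcs satisfies the following, where $v$ is the displacement of the sub-arc:
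\[
\text{it has at most }1.1|v|_1+r\text{ edges}\,,\qquad\text{and}\qquad\big|v/|v|-\mathbf t\big|\le\e\ \text{ if }|v|\ge r\,.
\]
Let $R'=C_1R$ for a large constant $C_1$, and let $Q_x=x+[-R',R']^2$. A \emph{double crossing} at $x$ is a pair of edge-disjoint arcs in $Q_x$, both meeting the ball $B(x,R)$, with all four ends on $\partial Q_x$.

\begin{lemma}\label{lem:local}
Let $x$ be a dual vertex of the box, and let $B$ be the set of sites of $\Lambda$ within sup-distance $R'+2$ of $x$. Under the zero-field Ising measure on $B$ with any boundary condition,
\begin{enumerate}
\item all arcs in $Q_x$ are straight, except with probability $L^{-20}$;
\item a double crossing at $x$ has probability at most $e^{-R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be the dual rectangle of $B$. The set $E=E(\sigma)\cap G$ is distributed as in Lemma~\ref{lem:bk}. Chaining Griffiths' inequality along a segment, in steps of large fixed length and at a large fixed distance from the boundary of $G$, gives
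\begin{equation}\label{eq:lower}
\langle y,y'\rangle_G\ge e^{-\tau(y'-y)-o(\log L)}\qquad\text{uniformly over vertices }y,y'\text{ of }G\,.
\end{equation}

(1) Suppose that $E$ contains a given arc with $k$ edges and displacement $v$. Erase the arc, and add modulo two a shortest path between its ends. This injection shows that the arc has probability at most $e^{-2\beta(k-|v|_1)}$. At most $4^k$ arcs with $k$ edges start at a given vertex. So, for large $\beta$, the bound on the number of edges fails with probability at most $Le^{-r}$.

Next, consider an arc from $y$ to $y'$, and let $\mathbf t$ be the direction of $y'-y$ (arbitrary if $y=y'$). Suppose that some sub-arc violates the condition on directions. Split the arc in three at the ends of this sub-arc. By Lemma~\ref{lem:bk}, \eqref{eq:convex} and \eqref{eq:lower}, for given endpoints this has probability at most $e^{-c\e^2r+o(\log L)}$. A union bound completes the proof, as $K_1$ is large.

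(2) Let $y_1,\dots,y_4$ be the four ends, and split each arc at a point of $B(x,R)$. The product in Lemma~\ref{lem:bk} is at most $\exp(-\sum\tau(y_i-x)+CR)$. Two of the vectors $y_i-x$, say the first two, make an angle of at most $\pi/2$. By \eqref{eq:convex} and \eqref{eq:lower},
\[
\langle P'\rangle_G\ge\langle y_1,y_2\rangle_G\langle y_3,y_4\rangle_G\ge\exp\Big(-\sum\tau(y_i-x)+cR'\Big)\,.
\]
It remains to take $C_1$ large.
\end{proof}

The next lemma supplies the random pieces that we will insert into contours.

\begin{lemma}\label{lem:fresh}
For each $V\in\Z^2$ with $r\le|V|\le L$, there is a random straight arc with displacement $V$ and direction $V/|V|$, called a \emph{fresh arc}, with the following property. For every arc $\lambda$ with displacement $v$,
\[
\PP(\text{the fresh arc begins with }\lambda)\le L\,q(\lambda)\,e^{\xi(V)\times v}\,.
\]
\end{lemma}

\begin{proof}
Choose among such straight arcs with probability proportional to $q$. Repeat the proof of Lemma~\ref{lem:local}(1) in the full plane with two sources that differ by $V$, using \eqref{eq:oz} in place of \eqref{eq:lower}. The first estimate there shows that an arc between the sources has $O(L)$ edges, so the union bounds cost only $L^C$. Hence the straight arcs have total weight at least $cL^{-1/2}e^{-\tau(V)}$. By \eqref{eq:rl} and \eqref{eq:oz}, the arcs that begin with $\lambda$ have total weight at most $Cq(\lambda)e^{-\tau(V-v)}$. Finally, $\tau(V)-\tau(V-v)\le\xi(V)\times v$ by \eqref{eq:convex}.
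\end{proof}

\subsection{The law of the large contours}\label{sec:large}
A contour is \emph{large} if its diameter exceeds $r$, and \emph{small} otherwise. The \emph{family} $\Gamma(\sigma)$ is the set of large contours of $\sigma$, and we write
\[
\pi(\Gamma)=\nu(\Gamma(\sigma)=\Gamma)\,.
\]
A family divides the box into a plus phase and a minus phase. We orient its contours so that the minus phase is on their left. Writing $A(\cdot)$ for signed area, $A(\Gamma)$ is then the area of the minus phase. We write $|\Gamma|$ for the total length.

\begin{definition}
A collection of closed lattice walks is \emph{$b$-tame} if, whenever two of its visits to vertices are at distance $d\le R/4$, they belong to the same walk and are at most $4d+b$ steps apart. A family is \emph{admissible} if it is $\ell_*$-tame, its contours have diameter at least $R$, and $|A(\Gamma)-aL^2|\le2C_0L^2/R$. Here $C_0$ is the constant of Proposition~\ref{prop:regular} below.
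\end{definition}

An $\ell_*$-tame family has $O(R)$ edges in each square of side $R/8$, so $|\Gamma|\le CL^2/R$.

For real $h$, let
\[
F_\Gamma(h)=\log\sum_{\sigma:\Gamma(\sigma)=\Gamma}w(\sigma)e^{hN(\sigma)}\,,
\]
with no constraint on $N(\sigma)$. Given $\Gamma$, the small contours form two hard-core polymer gases, with activities $z_h$ in the plus phase and $z_{-h}$ in the minus phase. Here $z_h(\gamma)$ is $e^{-2\beta|\gamma|}$ times the ratio of the minus and plus partition functions inside $\gamma$. Thus $z_h(\gamma)\le e^{-2\beta|\gamma|+|hA(\gamma)|}$, and the first two derivatives of $\log z_h(\gamma)$ are bounded by powers of $|\gamma|$.

The area of a contour is at most its length times its height. So the cluster expansion~\cite{KP}, \cite[Chapters 5 and 7]{FV} converges for large $\beta$, provided that only contours of height at most $1/|h|$ are allowed. In particular, for $|h|\le1/r$, it gives translation-invariant cluster weights $\Phi_h(\cC)$ with
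\begin{equation}\label{eq:decay}
\sum_{\cC\ni x}|\partial_h^k\Phi_h(\cC)|\,e^{\diam\cC}\le e^{-\beta}\qquad(k=0,1,2)\,.
\end{equation}
Anchor each cluster at the first site enclosed by one of its contours, and let $p(h)$ be the total weight of the clusters anchored at the origin. With $\psi(h)=h+p(-h)-p(h)$, we obtain
\begin{equation}\label{eq:expansion}
F_\Gamma(h)=p(h)L^2+\psi(h)A(\Gamma)-2\beta|\Gamma|-\sum_{\cC}\Phi_{\pm h}(\cC)\,.
\end{equation}
The sum is over the clusters anchored in $\Lambda$ that meet $[\Gamma]$ or leave the box, and the sign is the phase at the anchor. We have $\frac12\le\psi'\le2$ and $p'(0)=\alpha+O(e^{-r})$. In the same way, $\log q_G(\lambda)$ equals $-2\beta|\lambda|$ minus the total zero-field weight of the clusters in $G$ that meet $[\lambda]$. In all these formulas, the clusters of diameter greater than $r$ contribute $o(1)$ in total.

\begin{lemma}\label{lem:pi}
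Let $\Gamma$ be admissible. Then $F_\Gamma''\asymp L^2$ on $[-1/r,1/r]$, and $F_\Gamma(h)-nh$ has a unique minimizer $h(\Gamma)$ there. It satisfies
\begin{equation}\label{eq:field}
|h(\Gamma)|L^2\asymp|n-F'_\Gamma(0)|\,,\qquad n-F_\Gamma'(0)=m^*(aL^2-A(\Gamma))+O(|\Gamma|+L)\,,
\end{equation}
and in particular $|h(\Gamma)|\le C/R$. Moreover,
\begin{equation}\label{eq:pi}
\log\big(Z\pi(\Gamma)\big)=\min_{|h|\le1/r}\big(F_\Gamma(h)-nh\big)+O(\log L)\,.
\end{equation}
\end{lemma}

\begin{proof}
The formula for $F'_\Gamma(0)$ and the upper bound on $F_\Gamma''$ follow from \eqref{eq:decay} and \eqref{eq:expansion}. Consider the measure proportional to $w(\sigma)e^{hN(\sigma)}$ on $\{\Gamma(\sigma)=\Gamma\}$, under which $N$ has mean $F'_\Gamma(h)$ and variance $F''_\Gamma(h)$.

Call a site of $(3\Z)^2$ \emph{loose} if the eight sites around it have equal spins. Given all the other spins, the loose spins are independent Bernoulli variables with parameters in $[c,1-c]$. By Peierls' bound and Markov's inequality, there are at least $L^2/20$ loose sites with probability at least $0.9$. This gives $F''_\Gamma\ge cL^2$, and hence \eqref{eq:field}.

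Now take $h=h(\Gamma)$. By Chebyshev's inequality, the conditional mean of $N$ given the spins that are not loose is within $CL$ of $n$, with probability at least $0.9$. The local limit theorem for Bernoulli sums then shows that $N=n$ has probability at least $c/L$. This is \eqref{eq:pi}.
\end{proof}

\section{Traps and a priori regularity estimates}\label{sec:traps}

For $S\subset\{N=n\}$, let $\partial S$ be the set of $\sigma\in S$ that can be taken out of $S$ by exchanging two spins, not necessarily neighboring ones. Along a sequence $L\to\infty$, we call a nonempty set $S$ a \emph{trap} if $\nu(\partial S)\le\negl\cdot\nu(S)$.

\begin{lemma}\label{lem:cheeger}
If Theorem~\ref{thm:main} fails for some $\beta$ and $\mathcal I$, then along a sequence of $L$ and $n$ with $a\in\mathcal I$ there are sets $S$ with $\nu(S)\le\frac12$ such that $S$ and $S^c$ are both traps.
\end{lemma}

\begin{proof}
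Since $\min\nu\ge e^{-CL^2}$, Cheeger's inequality~\cite{LP} gives sets $S$ with $\nu(S)\le\frac12$ for which the stationary flow from $S$ to $S^c$ is at most $\negl\cdot\nu(S)$. An exchange of two distant spins can be performed along a lattice path from the minus site to the plus site: advance each minus spin in turn, starting with the last one, to the place that is waiting to be filled. This uses at most $2L$ nearest-neighbor exchanges, and every intermediate configuration differs from the initial one in at most four sites. Hence $\nu(\partial S)$ and $\nu(\partial S^c)$ are at most $L^C$ times the flow.
\end{proof}

Call a family \emph{regular} if its contours have diameter at least $3R$ and, for every $x\in\Gamma$, the set $\Gamma\cap B(x,R)$ is contained in a single straight arc. A regular family is $r$-tame. The first goal of this section is the following.

\begin{proposition}\label{prop:regular}
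There is a constant $C_0$ such that the following holds for every trap $S$. Under $\nu(\cdot\mid S)$, with probability $1-o(1)$, the family $\Gamma(\sigma)$ is regular and $|A(\Gamma)-aL^2|\le C_0L^2/R$. Moreover, the probability that there is a double crossing anywhere is at most $L^7e^{-R}$.
\end{proposition}

The second goal is to remove the small contours from the problem. Two admissible families are \emph{adjacent}, written $\Gamma\sim\Gamma'$, if they coincide outside a square of side $\ell_*$. A \emph{path} is a sequence of successively adjacent admissible families. Let
\[
\bar S=\{\Gamma\text{ admissible}:\nu(S\mid\Gamma)>\tfrac12\}\,,
\]
and let $\partial\bar S$ be the set of its elements that are adjacent to a family outside $\bar S$.

\begin{proposition}\label{prop:project}
If $S$ is a trap, then $\pi(\bar S)\ge(1-o(1))\nu(S)$ and $\pi(\partial\bar S)\le\negl\cdot\nu(S)$.
\end{proposition}

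We say that \emph{almost all} $\Gamma\in\bar S$ have a property if the exceptions have $\pi$-mass $o(\nu(S))$. For every set $\cB$ of families, $\pi(\bar S\cap\cB)\le2\nu(S\cap\{\Gamma\in\cB\})$. So the bounds of Proposition~\ref{prop:regular} carry over to $\bar S$.

\subsection{Exchanging two configurations}\label{sec:swap}
Given $\sigma$ and $\sigma'$, open each bond that has both ends in $\{\sigma<\sigma'\}$, or both ends in $\{\sigma>\sigma'\}$, independently with probability $1-e^{-4\beta}$. The resulting components of $\{\sigma\ne\sigma'\}$ are the \emph{two-replica clusters}. For fixed $\sigma+\sigma'$, the weight $w(\sigma)w(\sigma')$ is that of a zero-field Ising model at inverse temperature $2\beta$ on $\{\sigma\neq\sigma'\}$, and these are its Fortuin--Kasteleyn clusters. Therefore, exchanging $\sigma$ and $\sigma'$ on a union of clusters preserves the joint weight of spins and bonds.

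Call the pair \emph{$b$-close} if all components of $\{\sigma<\sigma'\}$ and of $\{\sigma>\sigma'\}$ have diameter at most $b$. A \emph{hybrid} of the pair is obtained by exchanging $\sigma$ and $\sigma'$ on a set of the following form: outside two horizontal strips of height $2b+1$, it is either the band between the strips or the complement of that band.

\begin{lemma}\label{lem:swap}
Let $\phi\ge0$ be supported on $b$-close pairs in $S\times S^c$. Let $\phi^*(\eta,\eta')$ be the maximum of $\phi$ over the pairs that have $(\eta,\eta')$ as a hybrid. Then
\[
\sum_{\sigma,\sigma'}\nu(\sigma)\nu(\sigma')\phi(\sigma,\sigma')\le L^Ce^{Cb}\sum_{\eta\in\partial S}\nu(\eta)\sum_{\eta'}\nu(\eta')\phi^*(\eta,\eta')\,.
\]
\end{lemma}

\begin{proof}
Order $\Lambda$ row by row. List the two-replica clusters according to their first sites, and list the sites of each cluster in order. Regard this list as a cycle. The partial sums of $(\sigma-\sigma')/2$ along it form a closed walk with steps $\pm1$.

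By the mountain-climbing lemma~\cite{Wh}, two climbers can go from a minimum of this walk to a maximum, on opposite sides of the cycle, while always staying at equal heights. Indeed, in the graph of pairs of positions at equal heights, the initial and final pairs are the only vertices of odd degree. At each stage, exchange $\sigma$ and $\sigma'$ on the interval between the climbers that contains their starting point. This gives a sequence of hybrids from $(\sigma,\sigma')$ to $(\sigma',\sigma)$. Both coordinates always have $n$ minus spins, and each changes by the exchange of two spins at every step. Hence one of these hybrids $(\eta,\eta')$ has $\eta\in\partial S$.

Its interval splits at most two clusters, across $O(b)$ bonds whose possible positions are determined by the two ends of the interval. Close these bonds. This changes the joint weight by a factor $e^{O(b)}$. We can recover $(\sigma,\sigma')$ and the original bonds from the hybrid, its bonds, the ends of the interval, and the $O(b)$ erased bits. Summing over the bonds gives the lemma.
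\end{proof}

\subsection{Proof of Proposition~\ref{prop:regular}}
Consider a grid of horizontal and vertical lattice lines of mesh $\bar R$, and its translates by multiples of $\bar R/2$. There are four such grids. Assign each point of the box to a grid at distance at least $\bar R/5$ from it, and fix one grid $\mathbb G$.

\medskip\noindent\textbf{Resampling the cells.}
Apply Lemma~\ref{lem:swap} with $\phi=\mathbf 1\{\sigma_{\mathbb G}=\sigma'_{\mathbb G}\}/\nu(\sigma_{\mathbb G})$ on $S\times S^c$. The sum over $\eta'$ is then at most one. So resampling all the spins off $\mathbb G$ moves only mass $\negl\cdot\nu(S)$ out of $S$. By reversibility of this resampling, every event $\mathcal E$ satisfies
\begin{equation}\label{eq:transfer}
\nu(\mathcal E\mid S)\le\max_\omega\nu(\mathcal E\mid\sigma_{\mathbb G}=\omega)+\negl\,.
\end{equation}

Let $\mu_h^\omega$ be proportional to $w(\sigma)e^{hN(\sigma)}$ on $\{\sigma_{\mathbb G}=\omega\}$. It is a product measure over the cells. The log-partition function of a full cell is convex in $h$, and it equals $\bar R^2$ times the infinite-volume pressure, up to $O(\bar R)$. The pressure has one-sided derivatives $\alpha$ and $1-\alpha$ at zero. So the mean density of minus spins in the cell is at least $1-\alpha-C/(h\bar R)$ if $h>0$, and at most $\alpha+C/(|h|\bar R)$ if $h<0$. Since $a\in\mathcal I$, there is an $h$ with $|h|\le C/\bar R$ for which $N$ has mean $n$.

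For this $h$, the variable $N$ is a sum of order $L^2/\bar R^2$ independent terms, each bounded by $\bar R^2$. By finite energy, each term has a characteristic function of modulus at most $1-ct^2$ on $[-\pi,\pi]$. In the Fourier inversion formula, the range $|t|>L^{-0.9}$ is therefore negligible. On $|t|\le L^{-0.9}$ the Gaussian approximation holds up to a factor $1+o(1)$. Thus $\mu_h^\omega(N=n)\ge L^{-2}$, and
\begin{equation}\label{eq:dominate}
\nu(\,\cdot\mid\sigma_{\mathbb G}=\omega)\le L^2\mu_h^\omega\,.
\end{equation}

\medskip\noindent\textbf{Regularity.}
If $x$ is assigned to $\mathbb G$, then the rectangle $B$ of Lemma~\ref{lem:local} lies in one cell. The field changes probabilities in $B$ by a factor of at most $e^{|h||B|}\le L$, because $K_4$ is large. By \eqref{eq:transfer}, \eqref{eq:dominate} and a union bound, we obtain the claim on double crossings. We also find that, with probability $1-o(1)$, all arcs in all the squares $Q_x$ are straight.

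In that case a contour contained in $Q_x$ is small. So every large contour that meets $B(x,R)$ leaves $Q_x$. If there is no double crossing, it follows that $\Gamma$ is regular.

\medskip\noindent\textbf{Area.}
Let $\chi_x$ be the indicator that the site $x$ is in the minus phase. Let $d_x$ be the minimum of $r$ and the distance from $x$ to $\Gamma$ and the walls. Put
\[
\varphi_x=\mathbf 1\{\sigma_x=-1\}-\alpha-m^*\chi_x\,,\qquad\text{so that}\qquad\sum_x\varphi_x=m^*(aL^2-A(\Gamma))\ \text{ on }\{N=n\}\,.
\]
Both $\varphi_x$ and $d_x$ depend only on the spins within distance $3r$ of $x$.

Under $\mu_h^\omega$, condition on $\Gamma$ and on the small contours that enclose a site of $\mathbb G$. The remaining contours form polymer gases as in Section~\ref{sec:large}. So for $x$ assigned to $\mathbb G$, the cluster expansion bounds the conditional mean of $\varphi_x$ in absolute value by $C|h|+Ce^{-d_x}$. The sums of $\pm\varphi_x-Ce^{-d_x}$ over the assigned sites of different cells are independent. By Hoeffding's inequality, their total is at most $L^2/R$, except with negligible probability.

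Now use \eqref{eq:transfer} and \eqref{eq:dominate}, and add up over the four grids. We obtain $|A(\Gamma)-aL^2|\le C(L^2/R+|\Gamma|)$, and $|\Gamma|\le CL^2/R$ when $\Gamma$ is regular.\qed

\subsection{Proof of Proposition~\ref{prop:project}}
We will show that
\begin{equation}\label{eq:project}
\sum_{\Gamma\sim\Gamma'}\pi(\Gamma)\,\nu(S\mid\Gamma)\,\nu(S^c\mid\Gamma')\le\poly\cdot\nu(\partial S)\,.
\end{equation}
This gives the bound on $\pi(\partial\bar S)$ at once. The terms with $\Gamma=\Gamma'$ show that the admissible families outside $\bar S$ carry a negligible part of $S$. Together with Proposition~\ref{prop:regular}, this gives the bound on $\pi(\bar S)$.

Let $\sigma$ and $\sigma'$ have adjacent families $\Gamma$ and $\Gamma'$. Away from the square where the families differ, the phases are the same and the spins along the large contours agree. So a connected subset of $\{\sigma<\sigma'\}$ or $\{\sigma>\sigma'\}$ that avoids the square lies in one phase. It is then enclosed by a small contour of $\sigma$ or of $\sigma'$. Hence the pair is $2\ell_*$-close. We apply Lemma~\ref{lem:swap} with $\phi=\mathbf 1\{\Gamma\sim\Gamma'\}/\pi(\Gamma')$ on $S\times S^c$. Its left-hand side is that of \eqref{eq:project}.

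Consider either coordinate of a hybrid. By tameness, $\Gamma'$ passes near the square along at most one arc, with $O(\ell_*)$ edges. Reset the $O(\ell_*)$ spins prescribed by this arc. All the contours of $\Gamma'$ are now present. Outside three horizontal strips of height $O(\ell_*)$, the configuration equals $\sigma$ or $\sigma'$ on each band. So no other contour has an arc of diameter greater than $r$ within a band, and all the other contours have height $O(\ell_*)$. A contour of $\Gamma'$ cannot be so thin, since it is tame and has diameter at least $R$.

This has two consequences. First, $\Gamma'$ is determined by $\eta$ and by the arc used in the reset. So each $\eta$ is compatible with at most $\poly$ families $\Gamma'$. Second, fix $\Gamma'$ and let $h=h(\Gamma')$. Since $|h|\ell_*$ is small, the cluster expansion still converges if we allow all contours of height $O(\ell_*)$, and this changes $F_{\Gamma'}(h)$ by $o(1)$. So the configurations $\eta'$ that are compatible with $\Gamma'$ have total mass at most
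\[
\poly\cdot Z^{-1}e^{F_{\Gamma'}(h)-nh}\le\poly\cdot\pi(\Gamma')\,,
\]
by \eqref{eq:pi}. Thus $\sum_{\eta'}\nu(\eta')\phi^*(\eta,\eta')\le\poly$, which proves \eqref{eq:project}.\qed

\section{Surgeries on contours and their cost}\label{sec:surgery}

From now on we work with families. Suppose that a random path starts from each $\Gamma$ in a set $\cB$. Its \emph{congestion} is
\[
\max_X\frac1{\pi(X)}\sum_{\Gamma\in\cB}\pi(\Gamma)\,\PP(\text{the path from }\Gamma\text{ visits }X)\,.
\]
Its \emph{final congestion} is defined in the same way, with ``ends at'' in place of ``visits''. A path from $\bar S$ either visits $\partial\bar S$ or ends in $\bar S$. So Proposition~\ref{prop:project} has the following consequence.

\begin{lemma}\label{lem:transport}
Let $S$ be a trap and $\cB\subset\bar S$. Suppose that from each $\Gamma\in\cB$ we construct, with probability at least $\frac12$, a path ending in a set $\cT$. If the congestion is at most $\poly$ and the final congestion is at most $\vartheta$, then
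\[
\pi(\cB)\le2\vartheta\,\pi(\bar S\cap\cT)+\negl\cdot\nu(S)\,.
\]
\end{lemma}

In this section we explain how paths are built and how their congestion is bounded.

\subsection{Gluing}
A \emph{draft} is a collection of closed dual walks in the box, each of diameter at least $2R$, obtained by concatenating arcs at a bounded total number of \emph{joints}. A draft may overlap itself near the joints. To \emph{glue} it, take the edges that it uses an odd number of times, decompose them into contours, and keep those of diameter at least $R$. Below we always have $r\le b\le C\ell$.

\begin{lemma}\label{lem:glue}
Gluing a $b$-tame draft gives one contour for each walk. The resulting family is $Cb$-tame, and it differs from the draft only within $Cb$ steps of the joints.
\end{lemma}

\begin{proof}
Two visits to a vertex are at most $b$ steps apart. So a stretch of the draft that is more than $b$ steps from every joint meets only the arc to which it belongs, and it is an arc of the new edge set. Keep those maximal such stretches that have more than $b$ steps. They are separated by portions of $O(b)$ steps. Each portion contains the end of the preceding stretch and the start of the following one, and by tameness it meets no other portion. The contour that leaves one stretch must therefore continue along the next.
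\end{proof}

A \emph{$b$-surgery} on a family $\Gamma$ consists of the following operations. Cut the contours at a bounded number of points. Discard some of the resulting arcs and translate the others. Insert a bounded number of initial segments of independent fresh arcs. Bridge the gaps by shortest lattice paths of length at most $b$, and glue. We require that $\Gamma$ and the draft be $b$-tame, that the nesting of the contours be unchanged, and that all discarded, moved and inserted arcs be at distance at least $2r$ from the walls.

Surgeries are turned into paths by two kinds of \emph{elementary steps}. The first alters a portion of $O(\ell)$ steps of the draft; this allows us to lengthen or shorten an arc. The second allows us to translate an arc by a unit vector: cut the arc at a point that runs along it, and translate only the part behind this point. By Lemma~\ref{lem:glue}, each elementary step leads to an adjacent family.

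We will need two formulas for the area. Translating an arc from $y$ to $y'$ by a vector $U$, with $|U|\le b$, changes the area by
\begin{equation}\label{eq:area1}
U\times(y'-y)+O(b^2)\,.
\end{equation}
Next, modify a closed curve in $\R^2$ at a bounded number of points $x_i$. At each one, either insert a curve with displacement $v_i$, or delete one with displacement $-v_i$, all of length at most $d$. If $\sum v_i=0$, then the new curve closes up, and the area changes by
\begin{equation}\label{eq:area2}
\sum_ix_i\times v_i+\mathcal Q\,,\qquad|\mathcal Q|\le Cd^2\,.
\end{equation}
Here $\mathcal Q$ is a quadratic form in the $v_i$, plus the signed areas between the short curves and their chords. It makes sense even if $\sum v_i\neq0$.

\subsection{The cost of a surgery}
Suppose that a surgery takes $\Gamma$ to $X$, both admissible. Let $h=h(\Gamma)$ and $\Delta A=A(X)-A(\Gamma)$. Let $s$ be the total length of the discarded and inserted arcs.

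\begin{lemma}\label{lem:ratio}
If $s+|\Delta A|\le CL$, then $|h(X)-h|\le C/L$ and
\[
\log\frac{\pi(X)}{\pi(\Gamma)}\ge\sum_{\lambda\text{ inserted}}\log q(\lambda)-\sum_{\lambda\text{ discarded}}\log q(\lambda)+\psi(h)\Delta A-C(b+|h|s)\,.
\]
The same holds if $X$ is obtained by replacing one contour $\gamma$ by another contour $\gamma'$, possibly near the walls. In that case $s=|\gamma|+|\gamma'|$, and the two sums are replaced by $\log(q_\Lambda(\gamma')/q_\Lambda(\gamma))$.
\end{lemma}

\begin{proof}
Let $H=F_X-F_\Gamma-\psi\,\Delta A$, and use \eqref{eq:expansion}. Consider a cluster of diameter at most $r$ that touches an arc more than $Cb$ steps from its ends. By tameness it touches no other arc. Such clusters cancel in $H$ if the arc is one that was kept. The clusters near the joints contribute $O(b)$, by \eqref{eq:decay}. Thus $H(0)$ equals the difference of the two sums up to $O(b)$, and $|H'|\le C(b+s)$. The same is true in the second case.

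It follows that $|F'_X-F'_\Gamma|\le CL$. Since $F''_X\ge cL^2$, the minimizer in \eqref{eq:pi} moves by $O(1/L)$, and the minimum changes by $F_X(h)-F_\Gamma(h)+O(1)$.
\end{proof}

Define the \emph{cost} of the surgery to be
\begin{equation}\label{eq:cost}
\sum_{\text{inserted}}\xi(V)\times v-\sum_{\text{discarded}}\tau(v)-\psi(h)\Delta A+C|h|s\,.
\end{equation}
Here $v$ is the displacement of the arc in question, $V$ is that of the fresh arc from which it is taken, and $C$ is the constant of Lemma~\ref{lem:ratio}.

\begin{lemma}\label{lem:cost}
Suppose that every family on the path from $\Gamma$ is obtained from $\Gamma$ by a $b$-surgery of cost at most $\mathfrak c$, with $s+|\Delta A|\le CL$. Then the congestion is at most $e^{\mathfrak c+Cb}$. If this is only assumed of the last family, then the same bound holds for the final congestion.
\end{lemma}

\begin{proof}
Attach a label to the surgery. It records the draft within $Cb$ steps of the joints, the type and original endpoints of every arc, and the vectors $V$. There are at most $e^{Cb}$ labels. Together, $X$ and the label determine the inserted arcs, and they determine $\Gamma$ apart from the discarded arcs.

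Bound $\pi(\Gamma)$ by Lemma~\ref{lem:ratio}, and the probability of the inserted arcs by Lemma~\ref{lem:fresh}. The weights $q$ of the inserted arcs cancel. By \eqref{eq:rl} and \eqref{eq:oz}, summing $q$ over a discarded arc with displacement $v$ gives at most $Ce^{-\tau(v)}$. What remains is the exponential of \eqref{eq:cost}, times $e^{Cb}\pi(X)$.
\end{proof}

\section{Global shape of the contours in a trap}\label{sec:shape}

\begin{definition}\label{def:round}
A contour $\gamma$ is \emph{round}, with center $z$ and radius $\varrho$, if there is a closed Lipschitz curve
\[
g(\theta)=z+\varrho\,(1+f(\theta))\,\xi(\theta)\,,\qquad|f|+|f'|\le C\delta\,,
\]
called its \emph{shadow}, and an order-preserving map $\theta\mapsto\gamma(\theta)\in\gamma$, with the following properties. We have $|\gamma(\theta)-g(\theta)|\le C\ell$ for all $\theta$, and each arc $\gamma[\theta,\theta']$ has at most $2\,\mathrm{length}(g[\theta,\theta'])+C\ell$ edges.
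\end{definition}

The constants in this definition will be increased a bounded number of times. A round contour is counterclockwise, and it satisfies $|\gamma|\le C\varrho$ and $A(\gamma)=A(g)+O(\varrho\ell)$. The goal of this section is the following.

\begin{proposition}\label{prop:round}
Let $S$ be a trap. Almost all $\Gamma\in\bar S$ are regular and consist of round contours with a common radius $\varrho=\varrho(\Gamma)$. This radius satisfies $\varrho\ge cR/\delta$ and $|h(\Gamma)|\varrho\le Cr$.
\end{proposition}

We may restrict attention to families that satisfy the first conclusion of Proposition~\ref{prop:regular}. The surgeries below change the area by $O(L)$, so they produce admissible families.

Cut each contour into \emph{pieces} with between $2\ell$ and $4\ell$ edges. Let $y_i$ be the starting point of the $i$-th piece and $v_i$ its displacement, so that $\ell\le|v_i|\le4\ell$. A piece is \emph{free} if it is at distance at least $\e R$ from the walls. A \emph{run} is a maximal string of consecutive free pieces; it may be a whole contour.

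\subsection{A bound on the effective field}

\begin{lemma}\label{lem:field}
For almost all $\Gamma\in\bar S$, every run has diameter at most $Cr/|h(\Gamma)|$.
\end{lemma}

\begin{proof}
Let $h=h(\Gamma)$ and $d=Mr/|h|$, for a large constant $M$. Suppose that a run has diameter greater than $2d$. Then it contains an arc from some point $y$ to its first exit $y'$ from $B(y,d)$. Choose a unit lattice vector $U$ with $\mathrm{sign}(h)\,U\times(y'-y)\ge d/2$, and translate this arc by $U$.

Every stage is a $Cr$-surgery with $|\Delta A|\le Cd$, so the congestion is polynomial. By \eqref{eq:area1} and $\psi'\ge\frac12$, the last stage has cost at most $-Mr/4+Cr$. For large $M$, the final congestion is therefore $o(1)$, and Lemma~\ref{lem:transport} applies.
\end{proof}

\subsection{The approximate Wulff equation}

\begin{lemma}\label{lem:wulff}
For almost all $\Gamma\in\bar S$ there are a number $\kappa$, and a vector $\zeta_j$ for each run $j$, such that
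\begin{equation}\label{eq:wulff}
|\xi(v_i)-\kappa y_i-\zeta_j|\le\delta\qquad\text{for every piece $i$ of every run $j$.}
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\Gamma$ satisfies Lemma~\ref{lem:field}, but that \eqref{eq:wulff} has no solution. There are two cases. Either one run has no solution $(\kappa,\zeta)\in\R^3$. Or there are two runs and a number $\kappa_0$ such that one run has no solution with $\kappa\le\kappa_0$, and the other has none with $\kappa\ge\kappa_0$. In both cases, Helly's theorem shows that the system is already unsolvable on at most eight pieces.

By the Hahn--Banach theorem, there are vectors $u_i$, indexed by these pieces, such that
\begin{equation}\label{eq:dual}
\sum_{i\in j}u_i=0\ \text{ for each run }j\,,\qquad\sum_iy_i\times u_i=0\,,\qquad\sum_i\xi(v_i)\times u_i<-\delta\sum_i|u_i|\,.
\end{equation}
Normalize them so that $\sum|u_i|=\e\ell$.

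We replace each selected piece by a fresh arc with displacement $v_i+u_i+O(1)$. To make room for it, within each run we translate the arc between two successive selected pieces by the corresponding partial sum $U_k$ of the $u_i$, rounded to the lattice. Nothing else moves. The path first performs the translations in unit steps, keeping them within $O(1)$ of $tU_k$ as $t$ increases from $0$ to $1$. It then replaces the selected pieces one at a time.

All points move by $O(\ell)$, and $\Gamma$ is regular. So every stage is a $C\ell$-surgery. In the last stage the gaps are bounded, and consecutive arcs are straight with directions that differ by $O(\e)$. So this stage is a $Cr$-surgery.

By \eqref{eq:area1} and summation by parts, $\Delta A$ equals $t\sum y_i\times u_i=0$, up to an error of the order of $\ell^2$ plus the diameters of the runs. By Lemma~\ref{lem:field} and $|h|\le C/R$, we get $|h|(|\Delta A|+s)\le Cr$ at every stage. Hence the congestion is polynomial. By \eqref{eq:convex} and \eqref{eq:dual}, the last stage has cost at most
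\[
\sum_i\big(\tau(v_i+u_i)-\tau(v_i)\big)+Cr\le-\delta\e\ell+C\e^2\ell+Cr\,.
\]
Since $\e\ll\delta$ and $K_2$ is large, the final congestion is $o(1)$. Lemma~\ref{lem:transport} concludes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:round}}
It remains to classify the regular families that satisfy \eqref{eq:wulff}. This step is deterministic.

By regularity, the points $y_i$ on a contour form a simple polygon with the same orientation as the contour. Let $\theta_i\in\R$ be the argument of $v_i$, lifted so that successive values differ by $O(\e)$. If a piece is not free, then the straight arc through it extends for a distance $R$ in both directions inside the box. So the piece is parallel to the nearby wall, up to $O(\e)$. There is no other strand between it and the wall, so the wall is on its right. In particular $\theta_i\in\frac\pi2\Z+O(\e)$, and the direction of the piece identifies the wall.

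\medskip\noindent\textbf{The polygons are almost convex.}
Suppose that $\kappa\ge0$. We claim that $\theta_k\ge\theta_i-C\delta$ whenever $i<k$. Within a run, take a minimal interval $[i,k]$ on which this fails. All the angles in it are $\theta_i+O(\delta)$, so $y_k-y_i$ has a nonnegative component in the direction $\theta_i$. On the other hand, the component of $\xi(\theta_k)-\xi(\theta_i)$ in that direction is less than $-2\delta$, if $C$ is large. This contradicts \eqref{eq:wulff}. So the claim holds within runs. It follows that the multiples of $\pi/2$ attached to successive non-free pieces cannot decrease, and the claim holds in general.

If $\kappa\le0$, the reverse inequality holds in the same way, and then all the polygons are clockwise. This is impossible, since $\Gamma\ne\emptyset$ and an outermost contour is counterclockwise. So $\kappa>0$. Every polygon then has total turning $2\pi$, and no contour lies inside another. Set $\varrho=1/\kappa$.

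Near a piece with $\theta_i=\pi/4+O(\e)$, the contour is free and straight over a distance $R$. So \eqref{eq:wulff} gives $\varrho\ge cR/\delta$.

\medskip\noindent\textbf{There are no flat parts.}
By almost convexity, each polygon splits cyclically into eight parts $J_0,I_0,\dots,J_3,I_3$. On $J_k$ the angles are $k\pi/2+O(\delta)$. On $I_k$ they stay between $k\pi/2+\delta$ and $(k+1)\pi/2-\delta$. Thus $I_k$ lies in a single run, and by \eqref{eq:wulff} it is a translate of a quarter of $\varrho\,\partial W$, up to $O(\delta\varrho)$. In particular, Lemma~\ref{lem:field} gives $|h(\Gamma)|\varrho\le Cr$.

Let $l_k$ be the length of $J_k$, and suppose for definiteness that $l_0$ is the largest. Since the polygon is closed,
\[
|l_k-l_{k+2}|\le C\delta(\varrho+l_0)\,.
\]
If $J_k$ is entirely free, then $l_k\le C\delta\varrho$ by \eqref{eq:wulff}.

Suppose that $l_0>C'\delta\varrho$ for a large constant $C'$. Then neither $J_0$ nor $J_2$ is entirely free, so the contour comes close to both the bottom wall and the top wall. Its height and width then satisfy
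\[
2\tau_0\varrho+l_1=L+O(\delta L)\,,\qquad2\tau_0\varrho+l_0\le L+O(\delta L)\,.
\]
As $l_0\ge l_1$, all four lengths equal $L-2\tau_0\varrho+O(\delta L)$. The contour therefore encloses an area
\[
L^2-(4\tau_0^2-|W|)\varrho^2+O(\delta L^2)\ge(a_\beta-C\delta)L^2\,.
\]
For small $\delta$, this contradicts $A(\Gamma)=(a+o(1))L^2$.

So all the $l_k$ are $O(\delta\varrho)$. There is then a single point $z$ such that $y_i=z+\varrho\,\xi(\theta_i)+O(\delta\varrho)$ along the whole polygon. Thus, at each of its points, the polygon is parallel up to $O(\delta)$ to the dilate of $\partial W$ about $z$ through that point. Since it turns exactly once, it is a radial graph as in Definition~\ref{def:round}. By straightness it is a shadow of the contour.\qed

\section{Reduction to a single droplet, and its fine shape}\label{sec:one}

Let $\varrho_0$ be defined by $\varrho_0^2|W|=aL^2$. A family is \emph{centered} if it consists of a single round contour $\gamma$, whose center is within $C\delta L$ of the center of the box, and $|A(\gamma)-aL^2|\le CL\ell$. Such a contour is at distance at least $cL$ from the walls, and $|h(\gamma)|\le C\ell/L$ by \eqref{eq:field}. A centered family is \emph{sharp} if it has a shadow with radius $\varrho_0$ for which
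\[
\varrho_0|f|\le D_0:=C_2\sqrt{L\ell}\,.
\]
The constant $C_2$ is chosen in the proof of the next proposition, which is the goal of this section.

\begin{proposition}\label{prop:sharp}
For every trap $S$, the sharp families in $\bar S$ have $\pi$-mass at least $e^{-C\ell}\nu(S)$.
\end{proposition}

\subsection{Surgeries on round contours}\label{sec:tools}
We begin with three tools that will be used repeatedly.

\medskip\noindent\textbf{Working with shadows.}
A fresh arc also has a shadow, namely the polygon through the ends of its pieces. Suppose that a bounded number of translated portions of shadows are concatenated into a closed curve. Suppose also that this curve follows $z+\varrho\,\xi(\theta)$ up to $O(\delta\varrho)$, with its direction within $O(\delta)$ of $\theta$, and that $\varrho\ge cR/\delta$. Translate the corresponding lattice arcs in the same way, up to rounding, and bridge the gaps.

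Two points of the curve at distance $d\le R$ are joined by a portion of length at most $1.1d$. So the resulting draft is $C\ell$-tame. Gluing it gives a round contour, whose area is that of the curve up to $O(\varrho\ell)$. A chain of such curves, whose cut points and translations change by small amounts, gives a path by means of elementary steps.

\medskip\noindent\textbf{Correcting the area.}
To \emph{push} a round contour is to translate its top quarter, $\gamma[\frac{3\pi}4,\frac{5\pi}4]$, vertically. By \eqref{eq:area1}, each unit of push changes the area by an amount of order $\varrho$. An error of $O(\varrho\ell)$ in the area can therefore be reduced to $O(\varrho+\ell^2)$ by a push of size $O(\ell)$. We can maintain this accuracy along a path by interleaving unit pushes. This adds only a bounded number of joints.

\medskip\noindent\textbf{Solving the constraints.}
For angles $\theta_1,\theta_2,\theta_3$ that are equally spaced up to $O(\delta)$, let $\mathsf M$ be the $3\times3$ matrix with columns
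\[
\big(\xi'(\theta_i),\ \xi(\theta_i)\times\xi'(\theta_i)\big)\,.
\]
The linear relation between the three vectors $\xi'(\theta_i)$ has positive coefficients, and $\xi\times\xi'>0$. So $\mathsf M$ is invertible, with $\|\mathsf M^{-1}\|\le C$.

\begin{lemma}\label{lem:browder}
Let $b(t)\ge0$, $\Psi(t,u)\in\R^3$ and invertible matrices $\mathsf M_t$ be continuous in $t\in[0,1]$ and in $u\in\R^3$ with $|u|\le b(t)$. Suppose that $|u-\mathsf M_t^{-1}\Psi(t,u)|\le b(t)$ throughout. Then there is a connected set of zeros of $\Psi$ that meets both $\{t=0\}$ and $\{t=1\}$.
\end{lemma}

\begin{proof}
Browder's theorem~\cite{Br} states that if $\mathcal K\subset\R^3$ is compact and convex and $T:[0,1]\times\mathcal K\to\mathcal K$ is continuous, then $\{(t,u):T(t,u)=u\}$ has a connected component that meets both ends. Apply it on a large ball, to the projection onto $\{|u|\le b(t)\}$ followed by $u\mapsto u-\mathsf M_t^{-1}\Psi(t,u)$.
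\end{proof}

A connected set contains finite chains with arbitrarily small steps between any two of its points. This is all that is needed to build a path.

\subsection{Collisions}
The next proposition is proved in Section~\ref{sec:wall}.

\begin{proposition}\label{prop:wall}
For each $\Gamma$ as in Proposition~\ref{prop:round}, select a contour $\gamma$. There is a random path from $\Gamma$, defined with probability at least $\frac12$, that has congestion at most $e^{C\ell}$ and alters only $\gamma$. At its end, $\gamma$ has been replaced by a round contour within distance $C\ell$ of $\gamma$. This contour has area $A(\gamma)+O(\varrho+\ell^2)$ and is at distance at least $\ell/2$ from the walls.
\end{proposition}

\begin{lemma}\label{lem:centered}
For every trap $S$, the centered families in $\bar S$ have $\pi$-mass at least $e^{-C\ell}\nu(S)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be as in Proposition~\ref{prop:round}. Since $A(\Gamma)=(a+o(1))L^2$, each contour has width and height at most $(1-c)L$. Apply Proposition~\ref{prop:wall}, and then translate the detached contour along a segment, in unit steps. During this translation $|h\,\Delta A|\le Cr$. So, by Lemma~\ref{lem:cost}, the combined path has congestion at most $e^{C\ell}$.

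If $\Gamma$ has a second contour, we aim at its center, displaced by $C\delta\varrho$ if necessary to stay at distance $\ell/3$ from the walls. The two interiors are disjoint at the start and would overlap at the end. We stop as soon as the moving contour comes within $R/2$ of another contour. The family is still admissible at that time. It has a double crossing, because $\varrho\ge cR/\delta$ is much larger than $R'$. By Lemma~\ref{lem:transport} and Proposition~\ref{prop:regular}, the families with two or more contours therefore have mass at most
\[
\big(e^{C\ell}L^7e^{-R}+\negl\big)\,\nu(S)=o(\nu(S))\,.
\]

So almost all $\Gamma\in\bar S$ have a single contour. Then $\varrho\asymp L$ and $|h(\Gamma)|\le Cr/L$, and \eqref{eq:field} gives $|A(\Gamma)-aL^2|\le CLr$. For these families we aim at the center of the box, and apply Lemma~\ref{lem:transport} again.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sharp}}
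Let $\gamma$ be centered, with shadow $g$. By the inverse function theorem, we may change $z$ and $\varrho$ by $O(\delta L)$ so that $z+\varrho\,\partial W$ passes through the three points $g(2\pi i/3)$. Take $z$ as the origin, and reparametrize $g$ as in Definition~\ref{def:round}. Then $f$ vanishes at three angles $\theta_1,\theta_2,\theta_3$, which are equally spaced up to $O(\delta)$.

Let $D=\varrho\max|f|$, and let the maximum be attained at $\theta_0$. Writing $x_i=g(\theta_i)$ and $\xi_i=\xi(\theta_i)$, we have
\begin{equation}\label{eq:points}
x_0=(\varrho\pm D)\,\xi_0\,,\qquad x_i=\varrho\,\xi_i\quad(i=1,2,3)\,.
\end{equation}
Also, $\theta_0$ is at distance at least $D/(C\delta\varrho)$ from the other three angles. We will show that a large value of $D$ allows a surgery of negative cost.

Given real numbers $u_0,\dots,u_3$, modify $g$ at each $x_i$ as follows. If $u_i<0$, delete $g[\theta_i,\theta_i+|u_i|/\varrho]$. If $u_i\ge0$, insert an initial portion of length $u_i|\xi'(\theta_i)|$ of the shadow of a fresh arc. The displacement of this fresh arc has length about $L/2$ and direction $\theta_i+O(1/L)$. In the notation of \eqref{eq:area2}, both cases give $v_i=u_i\xi'(\theta_i)+O(\delta|u_i|)$.

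Set $u_0=\pm tc_0D$, with the sign of \eqref{eq:points} and a small constant $c_0$. For $u=(u_1,u_2,u_3)$ with $|u|\le D$, let
\[
\Psi(t,u)=\Big(\sum_{i=0}^3v_i\,,\ \frac1\varrho\Big(\sum_{i=0}^3x_i\times v_i+\mathcal Q\Big)\Big)=\mathsf Mu+O(|u_0|+\delta|u|)\,.
\]
Lemma~\ref{lem:browder} applies with $b(t)=C|u_0|$, and the deleted portions are disjoint. We obtain a connected set of closed curves, all with the area of $g$, that starts at $g$ and reaches $t=1$. By Section~\ref{sec:tools}, it gives a path of $C\ell$-surgeries on $\gamma$ with $s+|\Delta A|\le CL$.

We now compute the cost. For a deleted portion, \eqref{eq:convex} gives $-\tau(-v_i)\le\xi_i\times v_i$. Since $|h|\le C\ell/L$, the cost is at most $\sum\xi_i\times v_i+C\ell$. By \eqref{eq:points} and $\Psi=0$,
\[
\varrho\sum_{i=0}^3\xi_i\times v_i=\mp D\,\xi_0\times v_0-\mathcal Q\le-cD|u_0|+Cu_0^2\le-c\,tD^2\,,
\]
provided that $c_0$ is small. By Lemma~\ref{lem:cost}, the congestion is at most $e^{C\ell}$. If we start only from contours with $D>M\sqrt{L\ell}$, then the final congestion is at most $e^{(C-cM^2)\ell}$.

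By Lemma~\ref{lem:transport}, for a large constant $M$ these contours carry at most half of the mass found in Lemma~\ref{lem:centered}. The others have $D\le M\sqrt{L\ell}$. Comparing areas shows that they also have $|\varrho-\varrho_0|\le C\sqrt{L\ell}$. So they are sharp, if $C_2$ is large enough.\qed

\section{Exchanging two droplets: proof of the main theorem}\label{sec:exchange}

\begin{proposition}\label{prop:exchange}
Any two sharp families $\gamma,\tilde\gamma$ can be joined by a path, in such a way that for every $X$,
\[
\sum_{(\gamma,\tilde\gamma):\text{ the path visits }X}\pi(\gamma)\pi(\tilde\gamma)\le e^{C\ell}\pi(X)\,.
\]
\end{proposition}

We first deduce the theorem.

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
Suppose that the theorem fails, and let $S$ be given by Lemma~\ref{lem:cheeger}. Let $\cT$ and $\tilde\cT$ be the sets of sharp families in $\bar S$ and in $\overline{S^c}$. The sets $\bar S$ and $\overline{S^c}$ are disjoint, so every path from $\cT$ to $\tilde\cT$ visits $\partial\bar S$. Apply Proposition~\ref{prop:sharp} to both traps, and then Propositions~\ref{prop:exchange} and~\ref{prop:project}. This gives
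\[
e^{-C\ell}\nu(S)\nu(S^c)\le\pi(\cT)\pi(\tilde\cT)\le e^{C\ell}\pi(\partial\bar S)\le\negl\cdot\nu(S)\,.
\]
Since $\nu(S^c)\ge\frac12$ and $e^{C\ell}$ is a fixed power of $L$, this is a contradiction.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:exchange}}}]
Translate the two shadows $g,\tilde g$ so that both have center $0$. Each of them differs from $\varrho_0\xi$ by $O(D_0)$, and its derivative differs from $\varrho_0\xi'$ by $O(\delta L)$.

\medskip\noindent\textbf{The intermediate curves.}
Let $\theta_i=2\pi i/3$ and $s_i=\theta_i+2\pi t/3$. For $|u|\le b(t):=C\delta\min(t,1-t)$, consider the two complementary cyclic lists of curves
\begin{align*}
H&:\quad\tilde g[\theta_i,s_i+u_i]\,,\ \ g[s_i,\theta_{i+1}]\qquad(i=1,2,3)\,,\\
\tilde H&:\quad g[\theta_i,s_i]\,,\ \ \tilde g[s_i+u_i,\theta_{i+1}]\qquad(i=1,2,3)\,.
\end{align*}
Join the successive curves of $H$ by six segments, which start at points $x_k$ and have displacements $c_k$. The same segments, reversed, join the curves of $\tilde H$. The areas of these two closed curves add up to $A(g)+A(\tilde g)$.

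If $\sum c_k=0$, then we can delete the segments, and both lists concatenate into closed curves, again called $H$ and $\tilde H$. The area of $H$ is given by \eqref{eq:area2}. We use that expression to define $\mathcal A(t,u)$ for all $(t,u)$, and we set
\[
\Psi(t,u)=\Big(-\frac1{\varrho_0}\sum_kc_k\,,\ \frac{\mathcal A(t,u)-(1-t)A(g)-tA(\tilde g)}{\varrho_0^2}\Big)\,.
\]

At $u=0$, the curves $g$ and $\tilde g$ are exchanged over equal angular intervals. So $\Psi(t,0)$ is $O(D_0/L)$, it is $O(\delta)$-Lipschitz in $t$, and it vanishes at $t=0$ and $t=1$. Changing $u_i$ inserts or deletes a portion of $\tilde g$ near $\varrho_0\xi(s_i)$. Hence, with $\mathsf M_t$ the matrix for the angles $s_i$,
\[
\Psi(t,u)=\Psi(t,0)+\mathsf M_tu+O(\delta|u|)\,,\qquad|\Psi(t,0)|\le C\min\{\delta t,\ \delta(1-t),\ D_0/L\}\,.
\]
Lemma~\ref{lem:browder} gives a connected set of zeros. Along it, $H$ goes from $g$ to a translate of $\tilde g$.

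At every zero we have $|u|\le CD_0/L$, so all six segments have length $O(D_0)$. The first-order terms of \eqref{eq:area2} for $H$ and $\tilde H$ are opposite, up to $O(D_0^2)$. Therefore
\begin{equation}\label{eq:sum}
A(H)+A(\tilde H)=A(g)+A(\tilde g)+O(L\ell)\,.
\end{equation}

\medskip\noindent\textbf{The path.}
Let $A_t=(1-t)A(\gamma)+tA(\tilde\gamma)$. Place $H$ and $\tilde H$ so that they start where the shadow of $\gamma$ originally started. They are then at distance at least $cL$ from the walls. Convert them into contours as in Section~\ref{sec:tools}. By \eqref{eq:sum}, pushes of size $O(\ell)$ turn these into contours $X$ and $\tilde X$ with
\[
A(X)=A_t+O(L)\,,\qquad A(\tilde X)=A_{1-t}+O(L)\,.
\]
The contours $X$ form a path from $\gamma$ to a translate of $\tilde\gamma$. We finish by translating this contour to $\tilde\gamma$, keeping $\tilde X$ fixed.

\medskip\noindent\textbf{The congestion.}
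All the contours $Y$ that occur here have length $O(L)$ and area $aL^2+O(L\ell)$. So $|h(Y)|\le C\ell/L$. By \eqref{eq:expansion} and \eqref{eq:pi},
\[
\pi(Y)=e^{O(\ell)}\,q(Y)\,\mathsf G(A(Y))\,,\qquad\mathsf G(A)=\frac1Z\min_{|h|\le C\ell/L}e^{F_\emptyset(h)+\psi(h)A-nh}\,.
\]
The function $\log\mathsf G$ is concave and $C\ell/L$-Lipschitz. Hence
\[
\mathsf G(A(\gamma))\,\mathsf G(A(\tilde\gamma))\le e^{C\ell}\,\mathsf G(A(X))\,\mathsf G(A(\tilde X))\,.
\]
The pairs $(\gamma,\tilde\gamma)$ and $(X,\tilde X)$ are made of the same arcs. As in Lemma~\ref{lem:ratio}, it follows that $q(\gamma)q(\tilde\gamma)=e^{O(\ell)}q(X)q(\tilde X)$. Thus $\pi(\gamma)\pi(\tilde\gamma)\le e^{C\ell}\pi(X)\pi(\tilde X)$.

As in Lemma~\ref{lem:cost}, the pair $(\gamma,\tilde\gamma)$ is determined by $(X,\tilde X)$ and one of $e^{C\ell}$ labels. Summing over the labels and over $\tilde X$ completes the proof.
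\end{proof}

\section{Detaching a droplet from the walls}\label{sec:wall}

It remains to prove Proposition~\ref{prop:wall}. The contour $\gamma$ has width and height at most $(1-c)L$. We assume that it is at distance at least $cL/2$ from the top and right walls; the other three cases are identical.

Let $\Lambda=\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_T$ be obtained by adding one site at a time. First add $\ell$ rows at the bottom, each from left to right. Then add $\ell$ columns on the left, each from top to bottom. Let $\mu_j$ be the unconstrained zero-field measure on $\Lambda_j$ with plus boundary conditions, and let $q_j(\gamma')=\mu_j(\gamma'\text{ is a contour})$. These measures are auxiliary: they serve only to produce random contours $\gamma_j$ from $\gamma$.

\begin{lemma}\label{lem:enlarge}
Given $\gamma$, there are random contours $\gamma=\gamma_0,\dots,\gamma_T$ and an event $\mathcal G$ of probability $1-o(1)$, such that for every $j$ and $\gamma'$,
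\begin{equation}\label{eq:kernel}
\sum_\gamma q_\Lambda(\gamma)\,\PP(\mathcal G,\ \gamma_j=\gamma'\mid\gamma)\le q_j(\gamma')\,.
\end{equation}
On $\mathcal G$, each $\gamma_j$ is a contour in $\Lambda_j$ that follows $\gamma$ within distance $Cr$ and is round with the same shadow. It coincides with $\gamma$ at distance more than $Cr$ from the bottom and left walls. Moreover, $\gamma_j$ and $\gamma_{j+1}$ differ only within distance $Cr$ of the added site.
\end{lemma}

\begin{proof}
\textbf{The coupling.}
Take $\eta_j\sim\mu_j$, coupled so that $\eta_{j+1}\le\eta_j$ and the two agree outside the minus cluster of the added site in $\eta_{j+1}$. This is the usual monotone coupling that explores the cluster. Independently, take $\sigma\sim\mu_0$. Also mark each bond independently with probability $e^{-4\beta}$.

Form the two-replica clusters of $(\sigma,\eta_j)$, using the unmarked bonds as the open ones. Exchange $\sigma$ and $\eta_j$ on the clusters that meet $\Lambda_j\setminus\Lambda$, and let $\sigma_j$ be the new first coordinate. This exchange preserves weights. It is a bijection between the pairs whose first coordinate is plus on $\Lambda_j\setminus\Lambda$ and those whose second coordinate is. Hence $\sigma_j\sim\mu_j$.

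On the exchanged clusters we have $\sigma=+$ and $\eta_j=-$. So each of them lies in a minus cluster of $\eta_j$, \emph{whatever $\sigma$ is}. We now condition on the event that $\gamma$ is a contour of $\sigma$, which has probability $q_\Lambda(\gamma)$.

\medskip\noindent\textbf{The good event.}
Let $\cN_j$ be the set of edges outside $\gamma$ that belong to $E(\sigma)\cup E(\eta_j)$ or are dual to a marked bond. Then $E(\sigma_j)\subset\gamma\cup\cN_j$. By Peierls' argument, a given set $F$ of edges is contained in $E(\eta_j)$ with probability at most
\[
e^{-\beta|F|}\prod_{e\in F}\Big(1+\sum_{\gamma'\ni e}e^{-\beta|\gamma'|}\Big)\le(2e^{-\beta})^{|F|}\,.
\]
The same holds for $E(\sigma)\setminus\gamma$. So $\PP(F\subset\cN_j)\le(5e^{-\beta})^{|F|}$.

Let $\mathcal G$ be the event that both of the following hold:
\begin{enumerate}
\item $\gamma$ is the only large contour of $\sigma$, and no $\eta_j$ has a large contour;
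\item for every $j$ and every arc of $\gamma$ with $r$ edges, the components of $\cN_j$ that touch the arc have at most $r/10$ edges in total.
\end{enumerate}
There are at most $C_*^{\,r}$ ways to attach $r/10$ edges to a given arc with $r$ edges, where $C_*$ is an absolute constant. So, for large $\beta$, a union bound gives $\PP(\mathcal G)=1-o(1)$.

\medskip\noindent\textbf{The contours $\gamma_j$.}
Work on $\mathcal G$, and let $\mathcal K_j$ be the component of $\gamma\cup\cN_j$ that contains $\gamma$. Take a straight arc of $\gamma$ whose displacement $v$ has $|v|_1=100r$, say with both coordinates nonnegative. Its ends are separated by $100r$ of the lines $\{x_1+x_2\in\Z+\frac12\}$, and each dual edge crosses exactly one line of this type.

By straightness, the nearby edges of $\gamma$ that come within distance $r$ of these $100r$ lines lie on an arc with at most $120r$ edges. By (2), at most $12r$ edges of $\cN_j$ are attached to that arc. So one of the lines is crossed locally by a single edge of $\mathcal K_j$. We call such an edge a \emph{link}.

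The links cut $\mathcal K_j$ into a cyclic chain of sets, each with $O(r)$ edges. Since all degrees in $E(\sigma_j)$ are even, $E(\sigma_j)$ contains either all the links or none. It contains those that are far from the bottom and left walls, because $\sigma_j=\sigma$ there. So one contour of $\sigma_j$ passes through all the links in order. This is $\gamma_j$.

By construction, $\gamma_j$ follows $\gamma$ within distance $Cr$. Its arcs are longer than the corresponding arcs of $\gamma$ by at most ten percent plus $Cr$, so it is round with the same shadow. By (1), $\sigma_j$ differs from $\sigma$ only within distance $r$ of the added sites, and $\sigma_j$ differs from $\sigma_{j+1}$ only within distance $3r$ of the last added site. This gives the remaining geometric claims.

Finally, on $\mathcal G$ the contour $\gamma$ is determined by $\sigma$. So the left-hand side of \eqref{eq:kernel} is at most the unconditional probability that $\gamma'$ is a contour of $\sigma_j$, which is $q_j(\gamma')$.
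\end{proof}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:wall}}}]
On $\mathcal G$, we map each $\gamma_j$ back into the original box.

Suppose that $\Lambda_j$ has $k$ complete new rows and a partial row. Cut the bottom quarter $\gamma_j[-\frac\pi4,\frac\pi4]$ at its last vertex that is not to the right of the end of the partial row. Translate the part of this quarter before the cut upwards by $k+1$, and the rest of the contour upwards by $k$. When a row is completed, translate the rest of the contour up by one more unit, in elementary steps. Once all the rows have been added, treat the columns in the same way, using the left quarter and translations to the right.

Gluing these drafts gives a path of families in the original box. The moving contour stays within distance $C\ell$ of $\gamma$, so it remains far from the other contours. It ends at distance at least $\ell/2$ from the walls. Its area is $A(\gamma)+O(\varrho\ell)$. By pushing the top quarter, which is far from all the walls, we keep the area at $A(\gamma)+O(\varrho+\ell^2)$.

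Let $X$ be a family on this path, and let $\hat\gamma$ be its contour built from $\gamma_j$. Except within $O(\ell)$ steps of the joints, each point of $\hat\gamma$ sees the same walls within distance $r$ as the corresponding point of $\gamma_j$ does in $\Lambda_j$. The cluster expansion therefore gives $q_\Lambda(\hat\gamma)=e^{O(\ell)}q_j(\gamma_j)$. Since $|h(\Gamma)|(\varrho+\ell^2)\le Cr$, the second part of Lemma~\ref{lem:ratio} yields
\[
\pi(\Gamma)\le e^{C\ell}\,\pi(X)\,\frac{q_\Lambda(\gamma)}{q_j(\gamma_j)}\,.
\]
The family $X$ and one of $e^{C\ell}$ labels determine the two walls being moved, the index $j$, the contour $\gamma_j$, and all the contours of $\Gamma$ other than $\gamma$. Summing over $\gamma$ by means of \eqref{eq:kernel} shows that the congestion is at most $e^{C\ell}$.
\end{proof}

\end{document}
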